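\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{pro}[theo]{Proposition}
\newcommand{\ES}{{\sf ES}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE\sf Among $2^{n+O(n^{1/3})}$ points of the plane,\\[2mm] some $n$ are in convex position}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\ES(n)$ be the least $N$ such that $N$ uniform random points in a disk contain, with probability one, $n$ points in convex position. This is the Erd\H{o}s--Szekeres number. We prove that $\ES(n)\le 2^{n+O(n^{1/3})}$. The best earlier bound known to us, obtained by Holmsen, Mojarrad, Pach and Tardos following Suk, is $2^{n+O(\sqrt{n\log n})}$. As a consequence, $n$ independent points with any common law that gives no mass to lines are in convex position with probability at least $2^{-n^2-O(n^{4/3})}$. The proof is elementary and recursive. The conjectured value $2^{n-2}+1$ remains open.
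\end{abstract}

\section{Introduction}

Logarithms are in base 2, the constants in $O(\cdot)$ are absolute, and $|S|$ is the cardinality of $S$. A finite subset of the plane is in \emph{general position} if no three of its points are collinear. It is \emph{generic} if, in addition, its abscissae are distinct. We write $x<y$ when $x$ lies to the left of $y$, and $s(x,y)$ for the slope of the line $xy$. A set is in \emph{convex position} if each of its points is a vertex of its convex hull, and $c(S)$ is the largest size of a subset of $S$ in convex position. A \emph{copy} of $S$ is the image of $S$ under a bijection that preserves the orientation of every triple. In general position, orientations decide whether a point lies in the triangle spanned by three others, so copies have the same value of $c$.

For a law $\mu$ on the plane giving no mass to lines, let $P^n_\mu$ be the probability that $n$ independent points with law $\mu$ are in convex position. Marckert \cite{Mar} computed it recursively for the uniform law on a disk, which is the most favourable convex domain \cite{Irl}. We study the unfavourable side of the question: how much convex position is unavoidable? Put
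\[
\ES(n)=\min\{N:\ c(S)\ge n \text{ for every set $S$ of $N$ points in general position}\}.
\]
A configuration in general position can be shrunk into the disk and perturbed without changing its orientations. Hence this definition agrees with the one in the abstract.

Our goal is a new upper bound on $\ES(n)$. The recursion behind it involves the following objects. A \emph{cup} of length $k\ge0$ is a sequence $x_0<\dots<x_k$ whose consecutive slopes increase, and a \emph{cap} is one whose consecutive slopes decrease. For a generic set $S$, let $a(S)$ and $b(S)$ be the largest lengths of a cup and of a cap in $S$, and set
\[
W(S)=a(S)+b(S).
\]
Cups and caps are in convex position, so $W(S)\le 2c(S)$. It is classical that $|S|\le 2^{W(S)}$. These two facts give only $\ES(n)\le 4^n$, because the longest cup and the longest cap need not fit together into a polygon. We shall pass to a copy of a large subset for which $W$ is not much larger than $c(S)$.

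For $x\in S$ and $s\in\mathbb R$, define the \emph{label} $\lambda_x(s)=(\alpha_x(s),\beta_x(s))$ as follows:
\begin{itemize}\itemsep0em
\item $\alpha_x(s)$ is the largest length of a cup of $S$ with rightmost point $x$ and all slopes $\le s$;
\item $\beta_x(s)$ is the largest length of a cap of $S$ with leftmost point $x$ and all slopes $\le s$.
\end{itemize}
Two nonempty subsets $A,B$ of $S$ form a \emph{steady pair} if $A$ lies entirely to the left of $B$ and there are integers $\alpha_A,\beta_A,\alpha_B,\beta_B$ such that
\[
\lambda_x(s(x,y))=(\alpha_A,\beta_A),\qquad \lambda_y(s(x,y))=(\alpha_B,\beta_B)
\qquad\text{for all } x\in A,\ y\in B.
\]
The \emph{gap} of the pair is $\Delta=(\alpha_B-\alpha_A)+(\beta_A-\beta_B)$.

\begin{theo}\label{main}
There are absolute constants $C$ and $W_0$ for which the following holds.
\begin{itemize}\itemsep0em
\item[$(i)$] For every $n\ge3$,
\[
\ES(n)\le 2^{\,n+Cn^{1/3}}.
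\]
\item[$(i')$] For every $n\ge 3$ and every law $\mu$ giving no mass to lines,
\[
P^n_\mu\ge n!\;2^{-n^2-Cn^{4/3}}.
\]
\item[$(ii)$] If $(A,B)$ is a steady pair with gap $\Delta$ in a generic set $S$, then $A$ and $B$ have generic copies $A'$ and $B'$ with
\[
W(A')+W(B')\le W(S)+c(S)+\Delta-2.
\]
\item[$(iii)$] Let $S$ be generic, with $W=W(S)\ge W_0$. Suppose that $|S|\ge 2^{W-E}$, where $\frac12W^{1/3}\le E\le \frac12W$. Then $S$ has a steady pair $(A,B)$ with gap at most $E/2$ and
\[
\log\min(|A|,|B|)\ge\log|S|-C\big(\sqrt{W/E}+\log W\big).
\]
\end{itemize}
\end{theo}

When the gap is small, $(ii)$ says that one of the two copies has $W$ at most about halfway between $c(S)$ and $W(S)$. Statement $(iii)$ bounds the number of points lost in finding such a pair. After $O(\log n)$ rounds we obtain $(i)$.

\medskip
Erd\H{o}s and Szekeres \cite{ES1,ES2} proved
\[
2^{n-2}+1\le \ES(n)\le\binom{2n-4}{n-2}+1
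\]
and conjectured that the lower bound is exact. The upper bound stayed at $4^{n-o(n)}$ until Suk \cite{Suk} proved
\[
\ES(n)\le 2^{\,n+O(n^{2/3}\log n)}.
\]
Holmsen, Mojarrad, Pach and Tardos \cite{HMPT} refined his argument to
\[
\ES(n)\le 2^{\,n+O(\sqrt{n\log n})}.
\]
Both proofs combine a positive fraction Erd\H{o}s--Szekeres theorem \cite{BV,PV} with Dilworth's theorem. Our proof uses neither, and so it also gives a new route to $\ES(n)=2^{n+o(n)}$.

For the uniform law on a fixed convex domain, $P^n_\mu=n^{-2n}e^{O(n)}$ by B\'ar\'any \cite{Bar}, and Valtr \cite{V1,V2} found exact formulas for parallelograms and triangles. General laws behave very differently. Some satisfy $P^n_\mu\le 2^{-\kappa n^2}$ for a constant $\kappa>0$ and all large $n$ \cite{GH}, so the order $n^2$ of the exponent in $(i')$ is correct.

\paragraph{Additional references}
Several ingredients are borrowed. Labelling points by lengths of monotone paths goes back to Chv\'atal and Koml\'os \cite{CK}. The encoding by lattice paths in Proposition \ref{labels} is a variant of the one of Moshkovitz and Shapira \cite{MS}. Related labels are used by Baek \cite{Baek}, and Baek and Balko \cite{BB} obtain the exact threshold $2^{n-2}+1$ for a relaxed problem in which the cup and the cap need not close up. Joining two convex chains taken from two well placed sets is a step of Suk's proof. The sets of a steady pair turn out to be mutually avoiding in the sense of \cite{Aro}. Proposition \ref{pair} is a form of the theorem of Pach and Solymosi \cite{PS} on dense crossing graphs of segments, and we prove it with Willard's partition \cite{Wil}. What we believe to be new is inequality $(ii)$, its iteration, and the control of the gap by a random walk estimate.

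\section{Proof of Theorem \ref{main}}

A \emph{walk} of length $W$ is a function $f:\{0,\dots,W\}\to\mathbb Z$ with $f(0)=0$ and increments $\pm1$. There are $2^W$ of them.

\begin{pro}\label{labels}
Let $S$ be generic and $W=W(S)$.
\begin{itemize}\itemsep0em
\item[$(a)$] If $x<y$ are in $S$ and $\sigma=s(x,y)$, then $\alpha_y(\sigma)>\alpha_x(\sigma)$ and $\beta_x(\sigma)>\beta_y(\sigma)$.
\item[$(b)$] There are pairwise distinct walks $f_x$, $x\in S$, of length $W$ such that
\[
f_x\big(\alpha_x(s)+\beta_x(s)\big)=\alpha_x(s)-\beta_x(s)\qquad\text{for all } s.
\]
In particular $|S|\le 2^W$.
\end{itemize}
\end{pro}

\Proof $(a)$ Take a cup ending at $x$ with all slopes $\le\sigma$. Its last slope, if it has one, differs from $\sigma$, since no three points are collinear. Appending $y$ therefore gives a longer cup with all slopes $\le\sigma$. In the same way, $x$ can be put in front of any cap that starts at $y$ and has all slopes $\le\sigma$.

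$(b)$ The functions $\alpha_x$ and $\beta_x$ are nondecreasing and bounded by $a(S)$ and $b(S)$. Choose a lattice path with unit east and north steps from $(0,0)$ to $(a(S),b(S))$ that passes through all the values of $\lambda_x$. If its $k$-th vertex is $(\alpha,\beta)$, so that $k=\alpha+\beta$, set $f_x(k)=\alpha-\beta$.

For $x<y$ and $\sigma=s(x,y)$, put $k=\alpha_x(\sigma)+\beta_x(\sigma)$ and $k'=\alpha_y(\sigma)+\beta_y(\sigma)$. Then
\begin{equation}\label{sep}
f_y(k')-f_x(k)=\big(\alpha_y(\sigma)-\alpha_x(\sigma)\big)+\big(\beta_x(\sigma)-\beta_y(\sigma)\big)>|k'-k|,
\end{equation}
because the two brackets are positive by $(a)$ and their difference is $k'-k$. This is impossible if $f_x=f_y$. \fin

\subsection{Proof of $(i)$}

We deduce $(i)$ from $(ii)$ and $(iii)$, which are proved independently below. Since $\ES(n)\le4^n$, we may assume $n\ge W_0$.

Let $S_0$ be a set in general position with $c(S_0)<n$. After a rotation it is generic. We construct generic sets $S_1,S_2,\dots$ with $c(S_j)<n$. Write $W_j=W(S_j)\le 2n$ and $E_j=W_j-n$. The construction stops at the first index $J$ for which
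\[
\log|S_J|<n\qquad\text{or}\qquad E_J<n^{1/3}.
\]

Suppose that it has not stopped at $j$. Then $W_j\ge n\ge W_0$ and $|S_j|\ge 2^{W_j-E_j}$. Moreover $\frac12W_j^{1/3}\le E_j\le\frac12W_j$, because $E_j\ge n^{1/3}$ and $W_j\le 2n$. So $(iii)$ provides a steady pair $(A,B)$ with gap at most $E_j/2$. By $(ii)$,
\[
W(A')+W(B')\le (n+E_j)+n+\tfrac12E_j .
\]
Let $S_{j+1}$ be whichever of $A'$ and $B'$ has the smaller $W$. It is a copy of a subset of $S_j$, so $c(S_{j+1})<n$. It also satisfies
\[
E_{j+1}\le\tfrac34E_j,\qquad
\log|S_{j+1}|\ge\log|S_j|-O\big(\sqrt{n/E_j}+\log n\big).
\]

Since $E_0\le n$, the construction stops with $J=O(\log n)$. For $j<J$ we have $E_j\ge(4/3)^{J-1-j}n^{1/3}$. Summing a geometric series gives
\[
\log|S_0|-\log|S_J|=O\big(n^{1/3}+\log^2n\big)=O(n^{1/3}).
\]
Finally $\log|S_J|<n+n^{1/3}$. In the first stopping case this is clear, and in the second it follows from $|S_J|\le2^{W_J}$. Hence $\log|S_0|\le n+O(n^{1/3})$. \fin

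\subsection{Proof of $(ii)$}

Write $a=a(S)$ and $b=b(S)$.

\medskip\noindent{\sl Step 1: no line through two points of $A$ separates two points of $B$.}
Let $x<x'$ be in $A$, let $\sigma=s(x,x')$, and let $y\in B$. The point $y$ is to the right of both $x$ and $x'$, so
\begin{equation}\label{side}
\begin{array}{l}
y \text{ above the line } xx'\ \Longrightarrow\ \sigma<s(x,y)\ \text{ and }\ \sigma<s(x',y),\\[1mm]
y \text{ below the line } xx'\ \Longrightarrow\ \sigma>s(x,y)\ \text{ and }\ \sigma>s(x',y).
\end{array}
\end{equation}
Suppose that $B$ has a point on each side. Then $\sigma$ lies between two slopes at which $\lambda_x$ equals $(\alpha_A,\beta_A)$, and the same is true for $\lambda_{x'}$. Labels are monotone, so $\lambda_x(\sigma)=\lambda_{x'}(\sigma)$. This contradicts Proposition \ref{labels}$(a)$.

\medskip\noindent{\sl Step 2: the copy $A'$.}
Fix $y_0\in B$ and take it as the origin. Then $A$ lies in the half-plane $\{(\xi,\eta):\xi<0\}$. On this half-plane define
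\[
\varphi(\xi,\eta)=(\eta/\xi,\,-1/\xi).
\]
The orientation determinant of three images is that of the three original points multiplied by $-1/(\xi_1\xi_2\xi_3)>0$. So $A'=\varphi(A)$ is a copy of $A$. The abscissa of $\varphi(x)$ is $s(x,y_0)$, so $A'$ is generic.

Furthermore, $\varphi(x)<\varphi(x')$ exactly when $y_0$ is on the left of the directed line from $x$ to $x'$. By Step 1, all of $B$ is then on the left of this line. This gives the following correspondence.
\begin{itemize}\itemsep0em
\item A cup of $A'$, read from left to right, comes from an \emph{outer chain}. This is a sequence in $A$ for which the directed line of each step has on its left both $B$ and all the other points of the sequence.
\item A cap of $A'$, read from right to left, comes from an \emph{inner chain}. This is a sequence in $A$ that turns left at each interior vertex, and for which the directed line of each step has $B$ on its right.
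\end{itemize}

\noindent{\sl Step 3: inner chains are short.} We claim that
\begin{equation}\label{innerA}
b(A')\le a-\alpha_A+\beta_A .
\end{equation}
Let $x_0,\dots,x_k$ be an inner chain. Call a step \emph{eastward} if the abscissa increases and \emph{westward} otherwise. The point $y_0$ is below the line of each eastward step and above the line of each westward step. By \eqref{side}, the slope of an eastward step is larger than $s(x,y_0)$ for both of its endpoints $x$. The slope of a westward step is smaller than $s(x,y_0)$ for both of its endpoints.

Suppose that a westward step of slope $\sigma$ is followed, at a vertex $x$, by an eastward step of slope $\sigma'$. Then $\sigma<s(x,y_0)<\sigma'$. The determinant of the direction vectors $(-1,-\sigma)$ and $(1,\sigma')$ is $\sigma-\sigma'<0$, so the chain turns right at $x$, which is excluded.

The chain therefore consists of $k_1\ge0$ eastward steps followed by $k_2\ge0$ westward steps. In each of the two parts the slopes increase along the chain, since all turns are left turns.

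The first part is a cup of $S$ that starts at $x_0$ and has all slopes larger than $s(x_0,y_0)$. By the definition of $\alpha_A$, there is a cup of length $\alpha_A$ that ends at $x_0$ and has all slopes at most $s(x_0,y_0)$. Their concatenation is a cup, so $k_1\le a-\alpha_A$.

The second part, read backwards, is a cap of $S$ with leftmost point $x_k$ and all slopes smaller than $s(x_k,y_0)$. So $k_2\le\beta_A$, and \eqref{innerA} follows.

\medskip\noindent{\sl Step 4: the copy $B'$.}
The half-turn $x\mapsto-x$ preserves slopes and orientations. It turns cups with rightmost point $x$ into caps with leftmost point $-x$, and conversely. Hence it exchanges $a$ with $b$ and $\alpha$ with $\beta$. Thus $(-B,-A)$ is a steady pair of $-S$, and its left set has label $(\beta_B,\alpha_B)$.

Steps 1--3, applied to this pair, give a generic copy $B'$ of $B$ with
\begin{equation}\label{innerB}
b(B')\le b-\beta_B+\alpha_B .
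\end{equation}
The cups of $B'$ come from outer chains of $B$. These are sequences in $B$ for which each step has on its left both $A$ and all the other points of the sequence.

\medskip\noindent{\sl Step 5: outer chains close up.}
Let $Q$ be the union of a longest outer chain of $A$ and a longest outer chain of $B$. The line of any step of either chain has all the other points of $Q$ strictly on one side. So both endpoints of the step are vertices of $\conv Q$. If one of the chains is a single point, this point is the leftmost or the rightmost point of $Q$, and again it is a vertex. Hence $Q$ is in convex position, and
\begin{equation}\label{outer}
a(A')+a(B')+2=|Q|\le c(S).
\end{equation}
Adding \eqref{innerA}, \eqref{innerB} and \eqref{outer} proves $(ii)$. \fin

\subsection{Proof of $(i')$}

Draw $N=\ES(n)$ independent points with law $\mu$. Almost surely they are distinct and in general position, so some $n$ of them are in convex position. The union bound gives
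\[
1\le\binom Nn P^n_\mu\le \frac{N^n}{n!}\,P^n_\mu ,
\]
and we conclude by $(i)$. \fin

\subsection{Proof of $(iii)$}

We first find many points whose walks stay close to one another. We then find a steady pair among these points.

\begin{pro}\label{tube}
Let $W$ be sufficiently large and $\frac12W^{1/3}\le E\le\frac12W$. Every family $\mathcal F$ of at least $2^{W-E}$ walks of length $W$ has a subfamily $\mathcal T$ with
\[
\log|\mathcal T|\ge\log|\mathcal F|-O\big(\sqrt{W/E}+\log W\big)
\]
such that, for all $f,g\in\mathcal T$ and all $k,k'\in\{0,\dots,W\}$,
\begin{equation}\label{close}
|f(k)-g(k')|\le\max\big(|k-k'|,\ E/2\big).
\end{equation}
\end{pro}

\Proof Put $\delta=E/8$, which is at least 1 for large $W$. Let $L_0$ be the power of two with $\sqrt{WE}\le L_0<2\sqrt{WE}$. Since $2E\le W\le8E^3$, we have
\begin{equation}\label{sizes}
2\delta\le L_0\le\min(2W,\,6E^2),\qquad W/E^2\le3\sqrt{W/E}.
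\end{equation}
For a power of two $L$ with $1\le L\le L_0$, the \emph{blocks of level} $L$ are the intervals $[jL,(j+1)L]\cap[0,W]$ with $0\le jL<W$. There are at most $3W/L$ of them. A block with left endpoint $e$ is \emph{rough} for $f$ if $|f(k)-f(e)|>\delta$ for some $k$ in the block. Let $R_L(f)$ be the number of rough blocks of level $L$. It vanishes when $L\le\delta$.

\medskip\noindent{\sl Most walks of $\mathcal F$ have few rough blocks.}
Choose $f$ uniformly among all $2^W$ walks, and put
\[
\theta=\frac{\delta^2}{4L}=\frac{E^2}{256L}.
\]
The blocks of level $L$ are rough independently of one another. The maximal form of Hoeffding's inequality \cite{Hoe} states that a simple random walk leaves $[-\delta,\delta]$ within $L$ steps with probability at most $2e^{-\delta^2/(2L)}=2e^{-2\theta}$. Therefore
\[
\mathbb E\,e^{\theta R_L}\le(1+2e^{-\theta})^{3W/L}\le\exp\big(6(W/L)e^{-\theta}\big).
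\]
By Markov's inequality, except with probability at most $e^{-2E}$, we have $\theta R_L\le 2E+6(W/L)e^{-\theta}$, that is,
\begin{equation}\label{rough}
R_L\le 512\,\frac LE+1536\,\frac W{E^2}\exp\Big(-\frac{E^2}{256L}\Big).
\end{equation}
There are at most $2+\log W$ levels, and $(2+\log W)e^{-2E}\le2^{-E-1}$ for large $W$. So at most $2^{W-E-1}\le|\mathcal F|/2$ walks violate \eqref{rough} at some level. We discard them.

For a remaining walk, sum \eqref{rough} over the levels. The exponentials have a bounded sum, because $L$ runs over powers of two up to $6E^2$. With \eqref{sizes} we get
\begin{equation}\label{total}
\sum_{L\le L_0}R_L=O\Big(\frac{L_0}E+\frac W{E^2}\Big)=O\big(\sqrt{W/E}\big).
\end{equation}
At most two levels satisfy $\delta<L<4\delta$. For each of them, \eqref{rough} gives $R_L=O(1+Ee^{-E/128})$. Hence
\begin{equation}\label{short}
\sum_{L<4\delta}R_L=O(1).
\end{equation}

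\noindent{\sl The code of a walk.}
Start from the $O(\sqrt{W/E})$ blocks of level $L_0$. Replace each rough block by the blocks of the next lower level that it contains (there are one or two), and repeat until no block is rough. Call the resulting blocks \emph{pieces}. They divide $[0,W]$ into consecutive intervals. By \eqref{total}, only $O(\sqrt{W/E})$ blocks are examined along the way.

A piece is \emph{short} if its level is less than $2\delta$. Since $L_0\ge2\delta$, a short piece comes from a rough block of level less than $4\delta$. By \eqref{short}, there are $O(1)$ short pieces.

The \emph{code} of $f$ consists of:
\begin{enumerate}\itemsep0em
\item the list of answers ``rough'' or ``not rough'' for the examined blocks, in depth-first order, which determines the pieces;
\item the integer $\lfloor f(e)/\delta\rfloor$ for each endpoint $e$ of a piece;
\item the exact value of $f$ at the left endpoint of each short piece.
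\end{enumerate}
The first item takes $O(\sqrt{W/E})$ bits. So does the second, since its first term is 0 and consecutive terms differ by at most 1. The third takes $O(\log W)$ bits. Let $\mathcal T$ be the set of remaining walks of $\mathcal F$ that have the most frequent code. It has the required size.

\medskip\noindent{\sl Verification of \eqref{close}.}
Let $f,g\in\mathcal T$. By symmetry we may assume $k\le k'$. The two walks have the same pieces, and $|f(e)-g(e)|\le\delta$ at each endpoint $e$ of a piece. Choose pieces $I\ni k$ and $I'\ni k'$ such that $I$ does not come after $I'$.

If $I=I'$, we compare both walks with their values at the left endpoint of $I$ and obtain $|f(k)-g(k')|\le3\delta$. If $I$ and $I'$ are adjacent, with common endpoint $e$, then
\[
|f(k)-g(k')|\le|f(k)-f(e)|+|f(e)-g(e)|+|g(e)-g(k')|\le2\delta+\delta+\delta=E/2 .
\]

Otherwise some piece $[e,e']$ lies between $I$ and $I'$, so that $k\le e<e'\le k'$. It is not the last piece, so its length equals its level. If it is short, then $f(e)=g(e)$, which gives $|f(e)-g(e')|\le e'-e$. If it is not short, then $|f(e)-g(e')|\le2\delta\le e'-e$. In both cases
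\[
|f(k)-g(k')|\le(e-k)+(e'-e)+(k'-e')=k'-k .
\]
This proves \eqref{close}. \fin

\begin{pro}\label{pair}
Let $S$ be generic with $W=W(S)\ge1$, and let $T\subset S$ satisfy $|T|\ge2^{17}W^7$. Then $S$ has a steady pair $(A,B)$ with $A,B\subset T$ and $|A|,|B|\ge2^{-17}W^{-7}|T|$.
\end{pro}

\Proof We first recall Willard's partition: a generic set of $4^jq$ points can be split into $4^j$ classes of $q$ points so that any line meets the convex hulls of at most $3^j$ classes.

To see this, halve the set by a vertical line. Then halve both parts simultaneously by a second line that contains no point of the set. Such a line exists by the ham sandwich theorem for two disjoint sets of even size whose union is in general position \cite[Section 3.1]{Mat}. The four parts lie in the four open quadrants of two crossing lines, and any line misses one of these quadrants. Repeating the construction inside each part proves the claim by induction on $j$.

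Let $j$ be the least integer with $W(3/4)^j\le1/4$, and put $r=4^j$. Since $(4/3)^5>4$, we have $r\le4(4W)^5=2^{12}W^5$. Put
\[
q=\Big\lfloor\frac{|T|}{2r}\Big\rfloor\ge\frac{|T|}{4r}.
\]
Apply the partition to the $rq$ leftmost points of $T$, and separately to the $rq$ rightmost points. Choose a class $U$ of the first partition and a class $V$ of the second, uniformly and independently.

For $x\in S$, the step function $\lambda_x$ has at most $W$ jumps. The \emph{jump lines} of $x$ are the lines through $x$ whose slope is a jump point of $\lambda_x$. Call $x\in U$ \emph{bad} if one of its jump lines meets $\conv V$. Call $y\in V$ bad if one of its jump lines meets $\conv U$.

Given $U$, each of its points is bad with probability at most $W3^j/4^j\le1/4$, and the same holds with $U$ and $V$ exchanged. The expected number of bad points is thus at most $q/2$. We fix $U$ and $V$ with at most $q/2$ bad points in total.

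If $x\in U$ is not bad, the slopes from $x$ to $\conv V$ form an interval that contains no jump point of $\lambda_x$. So $\lambda_x(s(x,y))$ does not depend on $y\in V$. This value has at most $(W+1)^2\le4W^2$ possibilities. Let $A$ be a largest set of points of $U$ that are not bad and share the same value, and define $B\subset V$ in the same way. Then $(A,B)$ is steady, and
\[
|A|,|B|\ge\frac q{8W^2}\ge\frac{|T|}{32\,rW^2}\ge\frac{|T|}{2^{17}W^7}.
\]
\fin

\noindent{\sl Proof of Theorem \ref{main}$(iii)$.}
The walks $f_x$, $x\in S$, are distinct, so they form a family of size $|S|\ge2^{W-E}$. Let $T$ be the set of points whose walks belong to the subfamily given by Proposition \ref{tube}. Then
\[
\log|T|\ge\log|S|-O\big(\sqrt{W/E}+\log W\big)\ge W/2-O(W^{1/3}).
\]
For $W_0$ large enough, Proposition \ref{pair} applies to $T$. It gives a steady pair $(A,B)$ in $T$ of the required size.

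Take $x\in A$ and $y\in B$. By \eqref{sep}, the gap is $\Delta=f_y(k')-f_x(k)$ for some $k,k'$ with $\Delta>|k'-k|$. Then \eqref{close} forces $\Delta\le E/2$. \fin

\section{Where the exponent $1/3$ comes from}

The geometric part of the proof loses little. Statement $(ii)$ discards no point of $A$ or $B$, and all the applications of Proposition \ref{pair} together cost a factor $2^{O(\log^2n)}$. The term $n^{1/3}$ comes from Proposition \ref{tube} alone.

A typical walk needs about $E^2$ steps to move by $E$. Describing a walk of length $n$ to precision $E$ therefore takes about $n/E^2$ bits, while a round of the recursion lowers $W$ by about $E$. The cost and the gain balance at $E=n^{1/3}$, and this is where we stop.

This explains the limit of the present argument and is not evidence against the Erd\H{o}s--Szekeres conjecture. A smaller error term along these lines seems to require treating all the codes in Proposition \ref{tube} together instead of keeping only the most frequent one. We have not succeeded in doing so.

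\end{document}
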